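\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cb}{C_b^\infty}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\title{On the global existence of solutions of the cubic Schr\"odinger and
Korteweg--de Vries equations with bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use nonoscillatory phase functions to show that the cubic Schr\"odinger
equation on the line, focusing or defocusing, has a unique global solution for
every initial datum which is bounded together with its derivatives. No decay,
periodicity, smallness or spectral condition is assumed. The same holds for
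the Korteweg--de Vries and modified Korteweg--de Vries equations. In the
focusing case the supremum of the solution grows at most linearly in time, and
an example shows that this rate occurs. In the defocusing case it grows more
slowly than any positive power of time.
\end{abstract}

\section{Introduction}

Given $\kappa\in\{1,-1\}$, the cubic Schr\"odinger equation on the line is
\begin{equation}
iu_t+u_{xx}=2\kappa|u|^2u .
\label{nls}
\end{equation}
It is called defocusing if $\kappa=1$ and focusing if $\kappa=-1$. We also
consider real solutions of the modified Korteweg--de Vries equation
\begin{equation}
u_t+u_{xxx}=6\kappa u^2u_x
\label{mkdv}
\end{equation}
and of the Korteweg--de Vries equation
\begin{equation}
u_t+u_{xxx}=6uu_x .
\label{kdv}
\end{equation}
The initial datum $u_0$ is taken in $\Cb$, the space of smooth functions on
$\R$ which are bounded together with each of their derivatives.

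For decaying or periodic data, conservation laws show that the solutions are
global. For a datum such as $\cos(x)+\cos(\sqrt2x)$, the conserved quantities
are infinite. Their localized versions do not form a closed system, because
each flux contains more derivatives than its density. Local solutions exist
\cite{DSS,Papenburg}. The question of whether they are global is raised for
(\ref{nls}) in \cite{DSS}. For (\ref{kdv}) with almost periodic data, it is
the first step in a problem of Deift \cite{Deift}.

Global solutions are known under additional hypotheses. For (\ref{nls}), these
include limit periodic data \cite{BE,Oh}, data satisfying spectral conditions
\cite{BM}, and data in modulation spaces with a finite spatial exponent
\cite{Klaus}. For (\ref{kdv}), they include small analytic quasi-periodic data
\cite{DG}, classes of reflectionless data \cite{Marchenko,BDGL}, and white
noise \cite{KMV}; bounded solutions of (\ref{kdv}) are unique \cite{CKV}. The
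closest earlier result is due to Kotani \cite{Kotani}. He constructs the flow
of (\ref{kdv}) for data whose Weyl functions have asymptotic expansions up to
a curve which approaches the real axis, and verifies this condition for smooth
almost periodic and ergodic data. To our knowledge, global existence for all
of $\Cb$ was not known for any of the three equations, and for (\ref{nls}) it
was not known even for general quasi-periodic data.

We prove it here, with explicit rates of growth. The starting point is an
observation of Heitman, Bremer and Rokhlin \cite{HBR}. A highly oscillatory
linear equation with a smooth coefficient need not have a nonoscillatory phase
function, but it acquires one after an extremely small change of the
coefficient, and the effect of this change on the solutions can be estimated
afterwards. We apply their observation to the linear system associated with
(\ref{nls}) and (\ref{mkdv}).

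The following heuristic argument explains why this helps. The linear system
depends on a frequency $k$. Its solutions determine a $2\times2$ matrix
$F(t,k)$, whose expansion in powers of $1/k$ encodes $u(t,0)$, $u_x(t,0)$, and
so on. This matrix evolves according to
\[
F(t,k)=\Phi(t,k)F(0,k)\Phi(t,k)^{-1},
\]
where $\Phi$ is entire in $k$. Suppose that at $t=0$ there were an exact
nonoscillatory phase function for all $|k|>K$. Then $F(0,\cdot)$ would be
holomorphic for $|k|>K$, and so would $F(t,\cdot)$. A bound for $F$ on one
circle would then control every derivative of $u$. This is the mechanism
behind the estimates of Lundina and Marchenko for reflectionless potentials
\cite{Lundina,Marchenko}.

For general bounded data, $F$ does not continue across the real axis. But
solutions of the linear system at frequency $k$ only feel the coefficient over
a distance $1/\Im k$. An approximate nonoscillatory phase function therefore
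describes $F(0,k)$ accurately down to $\Im k=|k|^{-p}$, for any fixed $p$.
Since the approximation has no singularity on the real axis, it supplies an
approximate continuation of $F$. It remains to bound $\Phi$ near the real axis
without knowing the size of $u$. We do this by the maximum principle when
$\kappa=-1$ and by positivity when $\kappa=1$.

Several devices are borrowed. Contours which approach the real axis appear in
\cite{Kotani}, and related high-energy expansions for potentials in $\Cb$ in
\cite{GPS}. An entire fundamental matrix is used in place of the Jost
solutions near the spectrum in \cite{Bilman}, and nonanalytic interpolation is
used for Riemann--Hilbert problems in \cite{MM}. Our example relies on the
known fact that the amplitudes of colliding solitons can add (see \cite{BT}
for the finite-gap version).

Section~\ref{s:prelim} collects standard facts, and Section~\ref{s:riccati}
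introduces the matrix $F$. The results are stated in
Section~\ref{s:overview}. Sections~\ref{s:backward} to \ref{s:defocusing}
establish a priori estimates, from which the principal result is deduced in
Section~\ref{s:limit}. Section~\ref{s:example} contains the example, and
Section~\ref{s:conclusions} lists some remaining questions.

\section{Preliminaries}\label{s:prelim}

We write $\|f\|_n=\max_{j\le n}\sup|f^{(j)}|$ and
$\langle k\rangle=1+|k|$. For a matrix $X$, $\|X\|$ is the operator norm and
$\Re X=(X+X^*)/2$. We let $\sigma_3=\diag(1,-1)$. If $X$ is $2\times2$ and
$\det X=1$, then $\|X^{-1}\|=\|X\|\ge1$.

\subsection{Schwartz solutions and Jost solutions}

For initial data in the Schwartz class, (\ref{nls}) and (\ref{mkdv}) have
global solutions which are smooth functions of $t$ with values in the Schwartz
class \cite{HNT,Kato}. We call these Schwartz solutions. Let
\[
v=\kappa\bar u,\qquad Q=\begin{pmatrix}0&u\\ v&0\end{pmatrix}.
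\]
Each equation is the compatibility condition of a pair
\begin{equation}
\psi_x=(-ik\sigma_3+Q)\psi,\qquad \psi_t=V\psi .
\label{lax}
\end{equation}
For (\ref{nls}) and (\ref{mkdv}), respectively,
\begin{align*}
V&=-2ik^2\sigma_3+2kQ+i\sigma_3(Q_x-Q^2), &\omega&=2k^2,\\
V&=-4ik^3\sigma_3+4k^2Q+2ik\sigma_3(Q_x-Q^2)+2Q^3-Q_{xx}, &\omega&=4k^3 .
\end{align*}
The next theorem can be found in \cite{AKNS,FT}.

\begin{theorem}\label{t:jost}
Suppose that $u$ is a Schwartz solution and that $\Im k>0$. Then the first
equation in (\ref{lax}) has unique solutions $\psi^\pm(t,x,k)$ such that
$e^{ikx}\psi^-\to(1,0)^T$ as $x\to-\infty$ and $e^{-ikx}\psi^+\to(0,1)^T$ as
$x\to+\infty$. They are holomorphic in $k$. The matrix
$Y(t,k)=(\psi^-,\psi^+)|_{x=0}$ tends to $I$ as $k\to\infty$, uniformly in the
half-plane. The functions $e^{-i\omega t}\psi^-$ and $e^{i\omega t}\psi^+$
solve the second equation in (\ref{lax}).
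\end{theorem}

\subsection{Subharmonic and holomorphic functions}

If $X(k)$ is a holomorphic matrix, then $\log\|X(k)\|$ is subharmonic. We use
two cases of the two-constants theorem \cite{Ransford}.

\begin{theorem}\label{t:two}
Suppose that $h$ is subharmonic on $\mathbb C$, that $c\in\R$, and that
$S\ge0$.
\begin{enumerate}
\item If $h\le0$ on $\R$ and $h\le S$ on the half-disc $|k-c|\le r$,
$\Im k\ge0$, then $h(c+iy)\le 4Sy/(\pi r)$ for $0\le y\le r$.
\item If $h\le0$ on $\mathcal I=[c-\frac12,c+\frac12]$ and $h\le S$ on the
disc $|k-c|\le2$, then $h(k)\le CS\operatorname{dist}(k,\mathcal I)^{1/2}$ on
that disc, where $C$ is an absolute constant.
\end{enumerate}
\end{theorem}

The following is Carath\'eodory's inequality. The singularity at infinity is
removable because $g$ omits a half-plane.

\begin{theorem}\label{t:cara}
Suppose that $g$ is holomorphic and $\Re g\ge0$ for $|k|>K$. Then
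$g=\sum_{j\ge0}c_jk^{-j}$, and $|c_j|\le2K^j\Re c_0$ for all $j\ge1$.
\end{theorem}

\subsection{Multisolitons}

The following is a case of the dressing construction \cite{ZS,FT}.

\begin{theorem}\label{t:soliton}
Suppose that $k_1,\dots,k_N$ are distinct points of the upper half-plane. Let
\[
\beta_j(k)=\frac{k-k_j}{k-\bar k_j},\qquad \theta(k)=kx+2k^2t,\qquad
z_j=e^{2i\theta(k_j)}.
\]
For each $(t,x)$ there is a unique matrix function $m(k)$ which is a product
of factors $I-P_j+\beta_j(k)P_j$, $1\le j\le N$, with $P_j$ orthogonal
projections of rank one, and which satisfies $m(k_j)(1,z_j)^T=0$ for all $j$.
It is obtained from the matrix belonging to any $N-1$ of the points by
multiplying on the left by one such factor. The function
$u=2i\lim_{k\to\infty}k\,m_{12}$ is a Schwartz solution of (\ref{nls}) with
$\kappa=-1$, and $me^{-i\theta\sigma_3}$ solves (\ref{lax}).
\end{theorem}

\section{Riccati formulation}\label{s:riccati}

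The ratios $a=\psi^-_2/\psi^-_1$ and $b=\psi^+_1/\psi^+_2$ satisfy
\begin{equation}
a_x=2ika+v-ua^2,\qquad b_x=-2ikb+u-vb^2 .
\label{riccati}
\end{equation}
These equations play the part of Kummer's equation in \cite{HBR}. Indeed, a
solution $a$ gives the solution $e^{-i\alpha}(1,a)^T$ of the linear system,
with the phase function $\alpha$ determined by $\alpha_x=k+iua$.

Wherever $Y$ is invertible we let $F=Y\sigma_3Y^{-1}$. If $a$ and $b$ are
finite at $x=0$, then
\begin{equation}
F\sigma_3=(I+B)(I-B)^{-1}
=\frac1{1-ab}\begin{pmatrix}1+ab&2b\\2a&1+ab\end{pmatrix},
\qquad B=\begin{pmatrix}0&b\\a&0\end{pmatrix}.
\label{cayley}
\end{equation}

Equations (\ref{riccati}) have unique formal solutions
$\sum_{j\ge1}a_jk^{-j}$ and $\sum_{j\ge1}b_jk^{-j}$. They are given by
\begin{equation}
a_1=\frac{iv}2,\qquad
a_{j+1}=\frac1{2i}\Bigl(\partial_xa_j+u\sum_{l=1}^{j-1}a_la_{j-l}\Bigr),
\qquad b_j=\kappa\bar a_j .
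\label{recursion}
\end{equation}
Inserting them into (\ref{cayley}) produces a formal series
$\sum_{j\ge0}F_jk^{-j}$ with $F_0=\sigma_3$. We denote by $F^N$ the sum of its
terms with $j\le N$.

Give $\partial_x^lu$ and its conjugate the weight $l+1$. By (\ref{recursion}),
the entries of $F_j$ are polynomials of weight $j$. For $j\ge1$, the $(1,2)$
entry is $2(-2i)^{-j}\partial_x^{j-1}u$ plus terms containing only derivatives
of lower order. Induction on $j$ yields the following.

\begin{lemma}\label{l:coeff}
Suppose that $\|F_j\|\le C_0K^j$ at some point for $1\le j\le n$. Then
$|\partial_x^ju|\le CK^{j+1}$ at that point for $0\le j<n$, where $C$ depends
only on $C_0$ and $n$.
\end{lemma}

Let $\Sigma=\diag(1,-\kappa)$ and $X^\dagger(k)=\Sigma X(\bar k)^*\Sigma$.
Since $b_j=\kappa\bar a_j$, each $\Sigma F_j$ is Hermitian, so that
$(F^N)^\dagger=F^N$. Also $Q^\dagger=-Q$, and hence $V^\dagger=-V$.

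We define $\Phi(t,k)$ by $\Phi_t=V(t,0,k)\Phi$ and $\Phi(0,k)=I$. It is entire
in $k$, and
\begin{equation}
\det\Phi=1,\qquad \Phi^\dagger=\Phi^{-1}.
\label{symmetry}
\end{equation}
Theorem~\ref{t:jost} gives $\Phi(t,k)Y(0,k)=Y(t,k)e^{-i\omega t\sigma_3}$.
Consequently,
\begin{equation}
F(t,k)=\Phi(t,k)F(0,k)\Phi(t,k)^{-1}
\label{evolution}
\end{equation}
whenever $Y(0,k)$ is invertible. From now on, $F$, $F_j$, $F^N$ and $B$ are
evaluated at $x=0$, and their first argument is the time.

\section{Overview and statement of the principal result}\label{s:overview}

\begin{theorem}\label{t:main}
Suppose that $u_0\in\Cb$, and that $u_0$ is real in the case of (\ref{mkdv}).
Then each of (\ref{nls}) and (\ref{mkdv}) has a solution
$u\in C^\infty(\R^2)$ with $u(0,\cdot)=u_0$ such that, for all $j\ge0$,
$\epsilon>0$ and $t\in\R$,
\begin{align}
\sup_x|\partial_x^ju(t,x)|&\le C_j(1+|t|)^{j+1} &&\text{if }\kappa=-1,
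\label{focbound}\\
\sup_x|\partial_x^ju(t,x)|&\le C_{j,\epsilon}(1+|t|)^{\epsilon}
&&\text{if }\kappa=1 .
\label{defbound}
\end{align}
Each constant depends only on its indices and on a bound for finitely many
derivatives of $u_0$. The solution is unique among classical solutions for
which $\|u(t)\|_3$ is bounded on bounded time intervals. For each $T$, the map
$u_0\mapsto u$ is continuous from $\Cb$ to $C([-T,T];\Cb)$.
\end{theorem}

\begin{corollary}\label{c:kdv}
Suppose that $u_0\in\Cb$ is real. Then the conclusions of
Theorem~\ref{t:main} hold for (\ref{kdv}), with the bound (\ref{defbound}).
\end{corollary}

\begin{corollary}\label{c:ap}
Suppose that $u_0\in\Cb$ is almost periodic. Then, for each of the three
equations, $u(t,\cdot)$ is almost periodic for all $t$. If
$u_0(x)=U_0(\nu x)$ with $\nu\in\R^r$ and $U_0\in C^\infty(\mathbb T^r)$, then
$u(t,x)=U(t,\nu x)$ with $U$ continuous on $\R\times\mathbb T^r$.
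\end{corollary}

The linear bound on $|u|$ in (\ref{focbound}) cannot be improved.

\begin{theorem}\label{t:sharp}
There exists $u_0\in\Cb$ for which the solution of (\ref{nls}) with
$\kappa=-1$ satisfies $\sup_x|u(6N,x)|\ge N$ for every positive integer $N$.
\end{theorem}

The main task is to prove (\ref{focbound}) and (\ref{defbound}) for Schwartz
solutions, with constants which do not depend on how fast the data decay. By
translation and time reversal, it suffices to do so at $x=0$ and for $t\ge0$.
Section~\ref{s:backward} compares $F(0,k)$ with its nonoscillatory
approximation $F^N(0,k)$. Section~\ref{s:continuation} uses this comparison to
reduce the estimates to bounds on $\Phi$ and $F$. Those bounds are proved in
Sections~\ref{s:focusing} and \ref{s:defocusing}.

\section{Backward error estimate}\label{s:backward}

The truncated series $A=\sum_{j\le N}a_jk^{-j}$ solves the first equation in
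(\ref{riccati}) exactly once $v$ is changed by $O(|k|^{-N})$. In \cite{HBR},
an exponentially small change is achieved, under a stronger hypothesis on the
coefficient, by means of a band-limited integral equation. We use truncation
instead, because we need holomorphic dependence on $k$.

\begin{lemma}\label{l:phase}
Suppose that $p\ge1$ and $N\ge2p+1$ are integers, and that $u$ is a Schwartz
function of $x$. Then there exist $K_0\ge2$ and $C$, depending only on $p$,
$N$ and a bound for $\|u\|_N$, with the following property. If $|k|\ge K_0$
and $\Im k\ge|k|^{-p}$, then $\psi_1^-$ and $\psi_2^+$ have no zeros,
$\|B\|\le1/2$, and
\begin{equation}
\Bigl|a-\sum_{j=1}^Na_jk^{-j}\Bigr|+\Bigl|b-\sum_{j=1}^Nb_jk^{-j}\Bigr|
+\|F-F^N\|\le C|k|^{p-N}.
\label{phasebound}
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=\Im k$. By (\ref{recursion}),
\[
A_x=2ikA+v+e-uA^2,\qquad |e|\le C|k|^{-N},\qquad |A|\le C|k|^{-1}.
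\]
We take $K_0$ so large that $w=1-\kappa|A|^2$ lies in $[1/2,2]$. Since
$v=\kappa\bar u$,
\[
w_x=-2w\Re(uA)+4\kappa\eta|A|^2-2\kappa\Re(\bar Ae).
\]
It follows that
\begin{equation}
\Bigl|2\Re(uA)+\frac{w_x}w\Bigr|\le C\bigl(\eta|k|^{-2}+|k|^{-N-1}\bigr)\le\eta
\label{amplitude}
\end{equation}
if $K_0$ is large. The difference $\delta=a-A$ satisfies
$\delta_x=(2ik-2uA)\delta-u\delta^2-e$. By (\ref{amplitude}), the function
$z=|\delta|/w$ satisfies
\[
z_x\le-\eta z+C_1z^2+C_1|k|^{-N}
\]
wherever it is finite and positive. At the level $z=2C_1|k|^{-N}/\eta$, the
right-hand side is at most
$C_1|k|^{-N}(4C_1^2|k|^{2p-N}-1)$, which is negative for large $K_0$. Since
$z\to0$ as $x\to-\infty$, it never reaches this level. So $a$ stays finite,
$\psi_1^-$ has no zeros, and $|a-A|\le C|k|^{p-N}$.

The function $-b(-x)$ solves the first equation in (\ref{riccati}) with
$(u,v)$ replaced by $(v(-x),u(-x))$, so the same argument applies to $b$. The
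remaining assertions follow from (\ref{cayley}).
\end{proof}

The lemma remains true, with the same $C$, when $K_0$ is increased.

\section{Continuation across the real axis}\label{s:continuation}

For a Schwartz solution $u$ and a fixed time $t$, we let
\[
G_0(k)=\Phi(t,k)F^N(0,k)\Phi(t,k)^{-1}.
\]
This matrix is holomorphic for $k\ne0$, and $G_0^\dagger=G_0$ by
(\ref{symmetry}).

\begin{theorem}\label{t:extract}
Suppose that $n\ge1$, $p\ge1$ and $q\ge0$ are integers, that $N=2p+2q+n+3$,
and that $K\ge K_0$, where $K_0$ is given by Lemma~\ref{l:phase} for $u_0$.
Suppose also that there is a constant $C_0$ such that, for $|k|\ge K$,
\begin{align}
&\|\Phi(t,k)\|\le C_0|k|^q\ \text{ and }\ \Re(G_0(k)\sigma_3)\ge-C_0
&&\text{if }0\le\Im k\le2|k|^{-p},\label{hypa}\\
&\Re(F(t,k)\sigma_3)\ge-C_0 &&\text{if }\Im k\ge|k|^{-p}.\label{hypb}
\end{align}
Then $|\partial_x^ju(t,0)|\le CK^{j+1}$ for $0\le j<n$, where $C$ depends only
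on $n$, $p$, $q$, $C_0$ and a bound for $\|u_0\|_N$.
\end{theorem}

\begin{proof}
Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and equal to
$1$ on $[2,\infty)$. Put $\chi(k)=\chi_0(|k|^p\Im k)$. For $|k|>K$ and
$\Im k\ge0$ we define
\[
G=\chi F(t,\cdot)+(1-\chi)G_0,
\]
and we extend $G$ to $\Im k<0$ by the rule $G^\dagger=G$. The extension equals
$G_0$ near the real axis, so it is smooth.

By (\ref{hypa}) and (\ref{hypb}), $\Re(G\sigma_3)\ge-C_0$ in the upper
half-plane. The same holds in the lower half-plane, because
$\Re(G(k)\sigma_3)$ and $\Re(G(\bar k)\sigma_3)$ are conjugate by the unitary
matrix $\Sigma\sigma_3$.

Let $f=\bar\partial G$ for $|k|>K$, and $f=0$ elsewhere. In the upper
half-plane, (\ref{evolution}) gives
\[
f=(\bar\partial\chi)\,\Phi\bigl(F(0,\cdot)-F^N(0,\cdot)\bigr)\Phi^{-1}.
\]
Thus $f$ is supported where $|\Im k|\le2|k|^{-p}$. By (\ref{phasebound}),
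(\ref{hypa}) and symmetry,
\[
\|f\|\le C|k|^{p}|k|^{2q}|k|^{p-N}=C|k|^{-n-3}.
\]
Let
\[
E(k)=\frac1\pi\int\frac{f(\zeta)}{k-\zeta}\,d^2\zeta,\qquad
E_j=\frac1\pi\int\zeta^{j-1}f(\zeta)\,d^2\zeta\quad(1\le j\le n).
\]
Then $\bar\partial E=f$, and $\|E\|$ and $\|E_j\|$ are at most $C$. As
$k\to\infty$ along the imaginary axis, $|k-\zeta|\ge|k|/2$ on the support of
$f$, so $E=\sum_{j=1}^nE_jk^{-j}+O(|k|^{-n-1})$.

The matrix $G-E$ is holomorphic for $|k|>K$, and
$\Re((G-E)\sigma_3)\ge-C$. We apply Theorem~\ref{t:cara} to
$\xi^*(G-E)\sigma_3\xi+C$ for every unit vector $\xi$. By polarization, $G-E$
is holomorphic at infinity.

Its coefficients can be computed along the positive imaginary axis, where
$G=F(t,\cdot)$. By Lemma~\ref{l:phase} applied to $u(t,\cdot)$, the constant
term is $\sigma_3$, and the coefficient of $k^{-j}$ is $F_j(t)-E_j$ for
$1\le j\le n$. (The constants in this last use of the lemma play no role.)
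Theorem~\ref{t:cara} now gives $\|F_j(t)\|\le CK^j$, and
Lemma~\ref{l:coeff} completes the proof.
\end{proof}

\section{Estimate in the focusing case}\label{s:focusing}

\begin{theorem}\label{t:foc}
Suppose that $u$ is a Schwartz solution of (\ref{nls}) or (\ref{mkdv}) with
$\kappa=-1$, and that $n\ge1$. Then
$|\partial_x^ju(t,0)|\le C(1+t)^{j+1}$ for $t\ge0$ and $0\le j<n$, where $C$
depends only on $n$ and a bound for $\|u_0\|_{n+11}$.
\end{theorem}

\begin{proof}
We take $p=4$, $q=0$ and $N=n+11$, fix $t$, and put $\tau=1+t$. Let
\[
\Omega=\{k:\ |k|>K_0,\ \Im k>|k|^{-4}\},\qquad
Z=\{k:\ \Im k\ge0\}\setminus\Omega .
\]
On $\overline\Omega$ we define
\begin{equation}
\Psi(k)=\Phi(t,k)\bigl(I+B(0,k)\bigr)e^{i\omega t\sigma_3}
=Y(t,k)\diag\bigl(Y_{11}(0,k),Y_{22}(0,k)\bigr)^{-1}.
\label{Psi}
\end{equation}
By Lemma~\ref{l:phase} and Theorem~\ref{t:jost}, $\Psi$ is holomorphic there
and tends to $I$ at infinity. Moreover, $F(t,k)=\Psi\sigma_3\Psi^{-1}$ and
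$|\det\Psi|\ge3/4$.

We will compare $\log\|\Psi\|$ and $\log\|\Phi\|$ with the function
\[
h(k)=\Im\frac{-1}{k+iL},\qquad L=60K_0,
\]
which is positive and harmonic for $\Im k>-L$. For $\Im k\ge0$,
\begin{equation}
C^{-1}(1+\Im k)\langle k\rangle^{-2}\le h(k)\le|k|^{-1}.
\label{hbounds}
\end{equation}

For $k_0\in Z$, let $\rho=K_0$ if $|k_0|\le K_0$ and $\rho=|k_0|^{-4}$
otherwise. Then $\Im k_0\le\rho$. Let $D(k_0)$ be the closed upper half-disc
with center $\Re k_0$ and radius $12\rho$. This radius is at most $L/5$, so
Harnack's inequality gives
\begin{equation}
h(k)\le3h(k_0)\qquad\text{for all }k\in D(k_0).
\label{harnack}
\end{equation}
Let $Z^*$ be the union of these half-discs and the set where $|k|\ge K_0$ and
$0\le\Im k\le2|k|^{-4}$. On $Z^*$ we have $\Im k\le C\langle k\rangle^{-4}$,
and therefore $|\Im\omega|\le C\langle k\rangle^{-2}\le Ch$.

By (\ref{phasebound}), $I+B(0,k)=I+k^{-1}X+O(|k|^{-2})$ on $\overline\Omega$.
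The matrix $X$ is anti-Hermitian because $b_1=-\bar a_1$. Hence
\[
\|(I+B(0,k))^{\pm1}\|\le1+C(1+\Im k)|k|^{-2}\le1+Ch .
\]
From this and (\ref{Psi}) we obtain
\begin{equation}
\bigl|\log\|\Psi\|-\log\|\Phi\|\bigr|\le C\tau h
\qquad\text{on }Z^*\cap\overline\Omega .
\label{compare}
\end{equation}

Since $\kappa=-1$, $V$ is anti-Hermitian and $\Phi$ is unitary for real $k$.
In particular, $\|\Re V\|=O(\langle k\rangle^2\Im k)$ on $Z$, with a constant
depending on $u$ and $t$. Gronwall's inequality shows that $\Phi$ is bounded
on $Z$. So for each $\epsilon>0$ the number
\[
S=\sup_Z\frac{\log\|\Phi\|}{h+\epsilon}\ge0
\]
is finite. We now bound it independently of $u$.

Since $\partial\Omega\subset Z$, (\ref{compare}) gives
\begin{equation}
\log\|\Psi\|\le(S+C\tau)(h+\epsilon)
\label{outer}
\end{equation}
on $\partial\Omega$. The left-hand side is subharmonic and tends to zero at
infinity, so (\ref{outer}) holds throughout $\Omega$. Using (\ref{compare})
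again, we see that $\log\|\Phi\|\le(S+C\tau)(h+\epsilon)$ on all of $Z^*$.

For $k_0\in Z$, we combine this with (\ref{harnack}) and apply the first part
of Theorem~\ref{t:two} on $D(k_0)$. The result is
\[
\log\|\Phi(t,k_0)\|\le\frac4{12\pi}\cdot3(S+C\tau)(h(k_0)+\epsilon).
\]
Thus $S\le(S+C\tau)/\pi$, and so $S\le C\tau$. Letting $\epsilon\to0$, we
conclude that $\log\|\Phi\|\le C\tau h$ on $Z^*$ and
$\log\|\Psi\|\le C\tau h$ on $\overline\Omega$.

Now let $K=K_0\tau$. By (\ref{hbounds}), $\tau h\le1$ for $|k|\ge K$. It
follows that $\Phi$ and $G_0$ are bounded by $C$ in the region of
(\ref{hypa}), and that $F(t,\cdot)$ is bounded by $C$ in the region of
(\ref{hypb}). Theorem~\ref{t:extract} applies.
\end{proof}

\section{Estimate in the defocusing case}\label{s:defocusing}

When $\kappa=1$, the matrix $\Phi$ is not unitary on the real axis. The
following positivity property takes the place of unitarity.

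\begin{lemma}\label{l:positive}
Suppose that $\kappa=1$, and that $u$ is a Schwartz function with
$|u|\le M$. Then $\Re(F\sigma_3)\ge0$ for $\Im k>0$, and
$\|F\|\le6M/\Im k$ for $0<\Im k\le2M$.
\end{lemma}

\begin{proof}
Let $\eta=\Im k$. Solutions of the first equation in (\ref{lax}) satisfy
$(|\psi_1|^2-|\psi_2|^2)_x=2\eta|\psi|^2$. Since $\psi^\pm\to0$ as
$x\to\pm\infty$, we have $|a|<1$ and $|b|<1$. So $\|B\|<1$, and the first
assertion follows from (\ref{cayley}).

By (\ref{riccati}), $|a|_x\le-2\eta|a|+2M$, and hence $|a|\le M/\eta$. In
particular, $|a|\le1/2$ when $\eta=2M$. The Schwarz--Pick lemma now gives
$(1+|a|)/(1-|a|)\le3\cdot2M/\eta$ for $\eta\le2M$. The same holds for $b$, and
(\ref{cayley}) yields the second assertion.
\end{proof}

\begin{theorem}\label{t:def}
Suppose that $u$ is a Schwartz solution of (\ref{nls}) or (\ref{mkdv}) with
$\kappa=1$. Suppose also that $n\ge3$ and $r\ge2$ are integers. Then
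\[
|\partial_x^ju(t,x)|\le C(1+t)^{(j+1)/(r-1)}
\qquad\text{for }t\ge0,\ x\in\R,\ 0\le j<n,
\]
where $C$ depends only on $n$, $r$ and a bound for $\|u_0\|_{50r+n+3}$.
\end{theorem}

\begin{proof}
We take $p=20r$, $q=5r$ and $N=50r+n+3$. Fix $T\ge0$, and let
\[
\tau=1+T,\qquad
M=1+\max_{j\le2}\ \sup_{0\le t\le T,\ x\in\R}|\partial_x^ju|^{1/(j+1)},\qquad
K=K_1(\tau M)^{1/r}.
\]
Here $K_1\ge4K_0$ will be chosen large. Neither $K_1$ nor the constants below
depend on $T$ or $M$. We fix $t\in[0,T]$ and write $\Phi(k)$ for $\Phi(t,k)$.

Let $c$ be real with $|c|\ge K/2$, so that $\tau M\le|c|^r$. Put
$\mathcal I=[c-\frac12,c+\frac12]$ and
$\Lambda=\max_{\mathcal I}\|\Phi\|\ge1$. Since $\|V\|\le C(|k|+M)^3$,
Gronwall's inequality gives $\log\|\Phi\|\le C|c|^{4r}$ for $|k-c|\le2$. By
the second part of Theorem~\ref{t:two}, applied to $\log\|\Phi\|-\log\Lambda$,
\begin{equation}
\|\Phi(k)\|\le C\Lambda\qquad\text{if }
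\operatorname{dist}(k,\mathcal I)\le|c|^{-8r}.
\label{near}
\end{equation}

Choose $\lambda\in\mathcal I$ with $\|\Phi(\lambda)\|=\Lambda$, and let
$k_1=\lambda+i|c|^{-9r}$. By (\ref{near}) and Cauchy's estimate, $\Phi(k_1)$
and $\Phi(\bar k_1)$ differ from $\Phi(\lambda)$ by $O(\Lambda|c|^{-r})$.
Lemma~\ref{l:phase} applies at $k_1$ and gives
$F(0,k_1)\sigma_3=I+O(|c|^{-1})$. From (\ref{symmetry}) and
(\ref{evolution}) we obtain
\[
F(t,k_1)\sigma_3=\Phi(k_1)F(0,k_1)\sigma_3\Phi(\bar k_1)^*
=\Phi(\lambda)\Phi(\lambda)^*+O(\Lambda^2|c|^{-1}).
\]
If $K_1$ is large, this and Lemma~\ref{l:positive} imply that
\[
\Lambda^2\le2\|F(t,k_1)\|\le12M|c|^{9r}\le12|c|^{10r}.
\]

By (\ref{near}), we now have $\|\Phi\|\le C|c|^{5r}$ and
$\|G_0\|\le C|c|^{10r}$ on the disc $|k-c|\le|c|^{-8r}$. Consequently
$\|G_0'\|\le C|c|^{18r}$ on the disc of half that radius. At the center,
\[
G_0(c)\sigma_3=\Phi(c)F^N(0,c)\sigma_3\Phi(c)^*\ge0,
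\]
because $F^N(0,c)\sigma_3$ is Hermitian and equals $I+O(|c|^{-1})$.

If $|k|\ge K$ and $0\le\Im k\le2|k|^{-20r}$, then these estimates with
$c=\Re k$ prove (\ref{hypa}). Lemma~\ref{l:positive} proves (\ref{hypb}).
Theorem~\ref{t:extract}, applied to all translates of $u$, gives
$|\partial_x^ju|\le CK^{j+1}$ on $[0,T]\times\R$ for $j<n$. In particular,
$M\le CK\le C(\tau M)^{1/r}$. Since $M$ is finite, it follows that
$M\le C\tau^{1/(r-1)}$, and then that $K\le C\tau^{1/(r-1)}$.
\end{proof}

\section{Solutions with bounded initial data}\label{s:limit}

\begin{lemma}\label{l:stable}
Suppose that $u$ and $\tilde u$ are classical solutions of one of (\ref{nls}),
(\ref{mkdv}) and (\ref{kdv}), and that $\|u(t)\|_3$ and $\|\tilde u(t)\|_3$
are at most $M$ for $|t|\le T$. Let $w=u-\tilde u$. Then
\begin{equation}
|w(t,y)|^3\le C\Bigl(\frac1\ell+
\int\sech\Bigl(\frac{x-y}\ell\Bigr)|w(0,x)|^2\,dx\Bigr)
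\label{stable}
\end{equation}
for all $|t|\le T$, $y\in\R$ and $\ell\ge1$, where $C$ depends only on $M$ and
$T$.
\end{lemma}

\begin{proof}
Let $\varphi(x)=\sech((x-y)/\ell)$ and $\mathcal E=\int\varphi|w|^2$. Both
$|\varphi'|$ and $|\varphi''|$ are at most $C\varphi/\ell$. For (\ref{nls}),
we have $w_t=iw_{xx}+O(|w|)$, so
\[
\mathcal E'=2\Im\int\varphi'\bar ww_x+O(\mathcal E).
\]
For the other two equations, $w_t+w_{xxx}=(gw)_x$ with $g$ and $g_x$ bounded,
so
\[
\mathcal E'=\int\bigl(3\varphi'ww_{xx}+\varphi''ww_x
+(\varphi g_x-\varphi'g)w^2\bigr).
\]
Since $w_x$ and $w_{xx}$ are bounded and $\int\varphi=\pi\ell$, in all cases
\[
|\mathcal E'|\le C\mathcal E+C\ell^{-1/2}\mathcal E^{1/2}
\le C(\mathcal E+\ell^{-1}).
\]
Hence $\mathcal E(t)\le C(\mathcal E(0)+\ell^{-1})$. Finally,
$|w|\ge|w(t,y)|/2$ within distance $|w(t,y)|/(4M)\le1/2$ of $y$, so
$|w(t,y)|^3\le C\mathcal E(t)$.
\end{proof}

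\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The
data $\chi(x/R)u_0(x)$, $R\ge1$, are bounded in $\Cb$. By
Theorems~\ref{t:foc} and \ref{t:def}, the corresponding Schwartz solutions
satisfy (\ref{focbound}) or (\ref{defbound}) uniformly in $R$. The equation
gives corresponding bounds on their time derivatives. By the Arzel\`a--Ascoli
theorem, a subsequence converges in $C^\infty_{\rm loc}(\R^2)$ as
$R\to\infty$. The limit is a solution which satisfies the same bounds.

Uniqueness follows by letting $\ell\to\infty$ in (\ref{stable}). If two data
in a bounded subset of $\Cb$ differ by at most $\delta\le1$, then
(\ref{stable}) with $\ell=1/\delta$ gives
\begin{equation}
\sup_{|t|\le T,\ x\in\R}|u-\tilde u|\le C\delta^{1/3}.
\label{holder}
\end{equation}
Interpolation with the bounds on higher derivatives proves continuity.
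\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:kdv}]
Let $c=\|u_0\|_0+1$. The interval $[1,\sqrt{2c}\,]$ is invariant, for
increasing $x$, under the equation $g_0'+g_0^2=u_0+c$. Taking a limit of
solutions started at points $x\to-\infty$, we obtain a solution $g_0$ on $\R$
with values in this interval. The equation bounds each derivative of $g_0$ in
terms of those of $u_0$.

Let $g$ be the solution of (\ref{mkdv}) with $\kappa=1$ and initial datum
$g_0$. By Miura's identity \cite{Miura} and Galilean invariance,
\[
u(t,x)=(g_x+g^2)(t,x-6ct)-c
\]
solves (\ref{kdv}). It has initial datum $u_0$ and satisfies (\ref{defbound}).
Uniqueness and continuity follow from Lemma~\ref{l:stable} as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ap}]
By (\ref{holder}), every $\delta$-almost period of $u_0$ is a
$C\delta^{1/3}$-almost period of $u(t,\cdot)$. For the second assertion, let
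$U(t,\vartheta)$ be the value at $(t,0)$ of the solution with initial datum
$U_0(\vartheta+\nu x)$. It is continuous by (\ref{holder}), and
$u(t,x)=U(t,\nu x)$ by uniqueness and translation invariance.
\end{proof}

\section{An example with linear growth}\label{s:example}

We arrange for $N$ solitons, initially a fixed distance apart, to collide
after a time proportional to $N$. Neighboring solitons have nearly equal
velocities, so we keep their eigenvalues apart by varying their amplitudes.

\begin{lemma}\label{l:collision}
There exist Schwartz solutions $u^N$, $N\ge1$, of (\ref{nls}) with
$\kappa=-1$ such that $|u^N(0,0)|\ge2N$ and the functions $u^N(-6N,\cdot)$
form a bounded subset of $\Cb$.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{t:soliton} with $k_j=\lambda_j+i\eta_j$. Here
$\eta_j-1$ is the fractional part of $j\sqrt2$, and $\lambda_j\in[-1,1]$ will
be chosen below. At $(t,x)=(0,0)$, every $z_j$ equals $1$. So
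$m=I-P+P\prod_j\beta_j$, where $P$ is the projection onto $(1,1)^T$, and
$u^N(0,0)=2\sum_j\eta_j\ge2N$.

The distance from $l\sqrt2$ to the integers is at least $1/(4l)$ for $l\ge1$.
Hence
\begin{equation}
|k_j-k_l|\ge|\eta_j-\eta_l|\ge\frac1{4|j-l|}\qquad(j\ne l).
\label{separated}
\end{equation}
Consider a block of $s+1$ consecutive indices which contains $j$. The
corresponding numbers $\eta_l$ are $1/(4s)$-separated. So among those with
$l\ne j$, the $\nu$th closest to $\eta_j$ is at distance at least $\nu/(8s)$.
Since $|k_j-\bar k_l|\le5$ and $|\beta_l(k_j)|\le1$, any product over indices
$l\ne j$ in the block satisfies
\begin{equation}
1\ge\prod_l|\beta_l(k_j)|\ge\frac{s!}{(40s)^s}\ge e^{-5s}.
\label{product}
\end{equation}

Let
\[
\Delta_j=\frac1{2\eta_j}\Bigl(\sum_{l>j}\log|\beta_l(k_j)|
-\sum_{l<j}\log|\beta_l(k_j)|\Bigr).
\]
This is a continuous function of $(\lambda_1,\dots,\lambda_N)\in[-1,1]^N$, and
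$|\Delta_j|\le5N/2$ by (\ref{product}). By Brouwer's theorem, we can choose
the $\lambda_j$ so that $\lambda_j=(20j-\Delta_j)/(24N)$ for all $j$. At the
time $t=-6N$ we have $|z_j|=e^{-2\eta_j(x-24N\lambda_j)}$, and therefore
\begin{equation}
|z_j|\,\frac{\prod_{l>j}|\beta_l(k_j)|}{\prod_{l<j}|\beta_l(k_j)|}
=e^{-2\eta_j(x-20j)} .
\label{position}
\end{equation}

Fix $x$, and let $n\in\{1,\dots,N\}$ minimize $|x-20n|$. Then
$x-20j\ge10(n-j)$ for $j<n$, and $20j-x\ge10(j-n)$ for $j>n$. Write
$m=Dm'$, where $m'$ belongs to the points $k_j$ with $j\ne n$, and $D$ is a
single factor. Let
\[
\beta_-=\prod_{j<n}\beta_j,\qquad \beta_+=\prod_{j>n}\beta_j,\qquad
(\mu_1,\mu_2)=m'\diag(\beta_-,\beta_+)^{-1}.
\]
The rational matrix $(\mu_1,\mu_2)$ equals $I$ at infinity and lies in $SU(2)$
for real $k$. In the upper half-plane, $\mu_1$ has at most simple poles, at
the $k_j$ with $j<n$, and $\mu_2$ has at most simple poles, at the $k_j$ with
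$j>n$. The conditions $m'(k_j)(1,z_j)^T=0$ show that the residues are
\[
c_j\mu_2(k_j),\quad c_j=-\frac{z_j\beta_+(k_j)}{\beta_-'(k_j)}\quad(j<n);
\qquad
c_j\mu_1(k_j),\quad c_j=-\frac{\beta_-(k_j)}{z_j\beta_+'(k_j)}\quad(j>n).
\]
By the $SU(2)$ symmetry, a pole of one column at $k_j$ corresponds to a pole
of the other column at $\bar k_j$, with a residue of the same norm. There are
no other poles. For $j<n$, (\ref{product}) and (\ref{position}) give
\[
|c_j|=\frac{2\eta_je^{-2\eta_j(x-20j)}}
{\prod_{j<l\le n}|\beta_l(k_j)|\prod_{j<l<n}|\beta_l(k_j)|}
\le4e^{-10|j-n|}.
\]
The same bound follows in the same way for $j>n$.

Let $y_j=|\mu_2(k_j)|$ for $j<n$ and $y_j=|\mu_1(k_j)|$ for $j>n$. We expand
the columns in partial fractions, and use (\ref{separated}) together with
$|j-l|\le2|j-n||l-n|$. This yields
\[
y_j\le1+8|j-n|\sum_{l\ne n}|l-n|\,|c_l|\,y_l .
\]
Since $8\sum_{l\ne n}|l-n|^2|c_l|\le64\sum_{s\ge1}s^2e^{-10s}<1/2$, it follows
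that $y_j\le2|j-n|$. So the norms of the residues have a sum which is bounded
by an absolute constant.

All poles lie in $|k|<3$. Hence, on the circle $|k|=5$, the matrices
$(\mu_1,\mu_2)^{\pm1}$ and $D^{\pm1}$ are bounded by an absolute constant. The
same is then true of
\[
m\sigma_3m^{-1}=D(\mu_1,\mu_2)\sigma_3(\mu_1,\mu_2)^{-1}D^{-1}.
\]
The functions $m_{21}/m_{11}$ and $m_{12}/m_{22}$ solve (\ref{riccati}) and
vanish at $k=\infty$, so their expansions are the formal series
(\ref{recursion}). The Laurent coefficients of $m\sigma_3m^{-1}$ are therefore
the matrices $F_j$ at the point $x$. Cauchy's estimate and
Lemma~\ref{l:coeff} bound each derivative of $u^N(-6N,\cdot)$ independently of
$x$ and $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Let $\chi$ be the cutoff used in the proof of Theorem~\ref{t:main}, and put
\[
u_0(x)=\sum_{N\ge1}\chi\Bigl(\frac{x-x_N}{R_N}\Bigr)u^N(-6N,x-x_N).
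\]
Here $R_N\ge1$, and the $x_N$ are chosen so that the intervals
$|x-x_N|\le2R_N$ are disjoint. By Lemma~\ref{l:collision}, $u_0$ lies in a
bounded subset of $\Cb$ which does not depend on these choices.

Theorem~\ref{t:main} allows us to apply Lemma~\ref{l:stable} to $u(t,x)$ and
$u^N(t-6N,x-x_N)$ for $|t|\le6N$, with a constant depending only on $N$. The
initial data of these solutions agree for $|x-x_N|\le R_N$. We choose first
$\ell$ and then $R_N$ so large that the right-hand side of (\ref{stable}) with
$y=x_N$ is at most $1$. Then $|u(6N,x_N)|\ge2N-1\ge N$.
\end{proof}

\section{Conclusions}\label{s:conclusions}

The equations (\ref{nls}), (\ref{mkdv}) and (\ref{kdv}) are globally well
posed in $\Cb$. The property of the data which replaces decay or periodicity
is the existence of an approximate nonoscillatory phase function, and
smoothness alone provides it.

Several questions remain. Each of our estimates uses finitely many derivatives
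of $u_0$, but we have not tried to minimize their number. We do not determine
whether defocusing solutions can be unbounded as $t\to\infty$, and we do not
address almost periodicity in time. For analytic data, it is natural to ask
whether the exponentially accurate phase functions of \cite{HBR} reduce
(\ref{defbound}) to a logarithmic bound. Finally, our argument depends on the
pair (\ref{lax}) and does not cover nonintegrable equations.

\end{document}
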